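# The minimax rate for estimating optimal transport maps without smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let the source be the uniform measure on a convex body in $\mathbb R^d$, or any positive Lipschitz log-concave density on it. Let the target be an arbitrary measure on the unit ball, observed through $n$ samples. We prove that the minimax squared $L^2$ risk for the optimal transport map is $n^{-\min\{1/2,\,2/(d+1)\}}$ up to logarithmic factors, and that semi-discrete transport to the empirical measure attains it. We also determine, up to logarithms, the dependence on the number of atoms of the target and the minimax rate for the potential.

## 1. Introduction

Bercu, Bigot, Gadat and Siviero [3] analyse a stochastic solver for transport from a continuous source to a target with $J$ atoms. Their guarantees hold for a fixed target and a fixed entropic regularization. In statistics and generative modelling, however, the discrete target is a sample, so $J$ grows. The object of interest is then the unregularized map to the population distribution, and this map is often discontinuous. We determine how accurately it can be estimated.

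### Setting

Throughout, $\Omega\subset\mathbb R^d$ is a convex body and $\rho$ is a probability density that is **log-concave, Lipschitz and positive on $\Omega$**. After a translation, $B(0,r_0)\subset\Omega$. Constants $c,C>0$ depend only on $d,\Omega,\rho$, and $\|\cdot\|$ is the $L^2(\rho)$ norm.

Let $\mathbb B$ be the closed unit ball. Let $\mathcal P_\infty$ be the set of all probability measures on $\mathbb B$, and $\mathcal P_J$ the set of those supported on at most $J$ points. For $\nu\in\mathcal P_\infty$, let $T_\nu=\nabla\varphi_\nu$ be the Brenier map from $\rho$ to $\nu$. We take $\varphi_\nu$ convex and $1$-Lipschitz on $\mathbb R^d$, with $\int\varphi_\nu\,d\rho=0$. Finally, $\nu_n$ is the empirical measure of $n\ge2$ independent samples from $\nu$.

### Results

Put
$$
\mathcal R(n,J)=
\begin{cases}
n^{-1/2},& d\le3,\\[2pt]
\min\Big\{J^{\frac{d-3}{2(d-1)}}\,n^{-1/2},\ \ n^{-\frac2{d+1}}\Big\},& d\ge4 .
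\end{cases}
$$

**Theorem 1 (maps).** For all $n\ge 2$ and $2\le J\le\infty$,
$$
c\,\mathcal R(n,J)\le\inf_{\widehat T}\sup_{\nu\in\mathcal P_J}\mathbb E\|\widehat T-T_\nu\|^2\le\sup_{\nu\in\mathcal P_J}\mathbb E\|T_{\nu_n}-T_\nu\|^2\le C(\log n)^3\,\mathcal R(n,J).
$$
The infimum is over all estimators, which may use $\rho$.

**Theorem 2 (potentials).** With $\kappa=\min\{1/2,2/d\}$,
$$
c\,n^{-2\kappa}\le\inf_{\widehat\varphi}\sup_{\nu\in\mathcal P_\infty}\mathbb E\|\widehat\varphi-\varphi_\nu\|^2\le\sup_{\nu\in\mathcal P_\infty}\mathbb E\|\varphi_{\nu_n}-\varphi_\nu\|^2\le C(\log n)^4\,n^{-2\kappa}.
$$

Nothing is assumed about the continuity of the map, the sizes of the weights or the separation of the atoms. The proof also gives stability in the total variation norm $\|\cdot\|_1$.

**Proposition 3.** For $\nu,\nu'\in\mathcal P_\infty$ and $0<t\le1/2$,
$$\|T_{\nu'}-T_\nu\|^2\le C\big(t+\|\nu'-\nu\|_1\log(1/t)\big).$$

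The rate remains attainable when the source is accessed through samples, as in [3].

**Corollary 4.**

(a) Let $0\le\varepsilon\le1/n$. Then $n^3$ steps of projected, averaged stochastic gradient descent on the $\varepsilon$-regularized semi-dual problem between $\rho$ and $\nu_n$ give a map satisfying the upper bound of Theorem 1.

(b) Suppose $\rho$ is uniform on an unknown convex body. From $n\ge d+1$ samples of each of $\rho$ and $\nu$, one can estimate $T_\nu$ with risk at most $C(\log n)^3\mathcal R(n,\infty)$.

The logarithmic factors are not optimized, and sources with unbounded support are not covered.

### Previous results

*Smooth maps.* The minimax theory of Hütter and Rigollet [11] and Manole et al. [14] assumes a smooth, strongly convex potential. For bi-Lipschitz maps and $d\ge5$ the rate is $n^{-2/d}$. González-Sanz, Mordant and Sheng [9] obtain the exponent of Theorem 2, in $L^1$, for strongly convex $C^{3,\alpha}$ potentials.

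*Fixed discrete targets.* Pooladian, Divol and Niles-Weed [19] began the study of discontinuous maps by proving the rate $n^{-1/2}$ in this case. Genans et al. [8] obtain that rate by stochastic gradient descent when the source is sampled. In both papers the constants depend on the target.

*Arbitrary targets.* Cazelles, Pauwels and Portales [5] obtain an $L^1$ rate of roughly $n^{-1/(4d)}$ and leave the optimal rate open. Stability inequalities, some valid for more general sources than ours, give the following bounds for $d\ge5$.

| Method | Squared $L^2$ risk |
|---|---|
| $W_1^{1/6}$ stability, Delalande and Mérigot [7] | $n^{-1/(3d)}$ |
| Sharp $W_1^{1/4}$ stability, Mérigot [15] | $n^{-1/(2d)}$ |
| Sharp $W_2^{1/3}$ stability [18, 21] | $n^{-2/(3d)}$ |
| A dual error bound of the type in [5, 15], see (11), with the empirical process bound of [6] | $n^{-1/d}$ |
| **Theorem 1, upper and lower bound, up to logarithms** | $n^{-2/(d+1)}$ |

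So in high dimension, dropping all smoothness costs exactly one dimension in the exponent for maps. It costs nothing in the exponent for potentials.

### Method

As in [3], the central object is the Hessian $H$ of the semi-dual objective. As in [9], we test the sampling error against solutions $G$ of a linear equation $HG=f$. Elliptic regularity is not available here. Our substitute is that moving the dual vector by $\sigma G$ destroys Laguerre cells of total mass only $O(\sigma)$. Outside those cells, $\sigma G$ is a difference of two convex functions.

This is a contact-set argument in the tradition of Alexandrov–Bakelman–Pucci and Lin [13]. Inequalities of Brunn–Minkowski type were used for related problems in [7, 17]. To bound the complexity of the resulting functions, we combine volume products with $\epsilon$-nets, an idea of Arya, da Fonseca and Mount [1].

## 2. Reduction to a linear equation

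Fix distinct points $y_1,\dots,y_J\in\mathbb B$. For $v\in\mathbb R^J$ define
$$
\Phi_v(x)=\max_i(x\cdot y_i+v_i),\qquad L_i(v)=\{x\in\Omega:\Phi_v(x)=x\cdot y_i+v_i\},\qquad m_i(v)=\rho(L_i(v)).
$$
Then $\nabla\Phi_v$ is the Brenier map to $\sum_i m_i(v)\delta_{y_i}$. Let $U=\{v:m_i(v)>0\text{ for all }i\}$. We use two standard facts.

**(S1)** If $\nu^k\to\nu$ weakly in $\mathcal P_\infty$, then $T_{\nu^k}\to T_\nu$ in $L^2(\rho)$ [23, Corollary 5.23]. By Poincaré's inequality the potentials converge too.

**(S2)** Every positive probability vector equals $m(v)$ for some $v\in U$, unique up to an additive constant. The map $m$ is $C^1$ on $U$, and $H=Dm(v)$ is given by
$$
(Hg)_i=\sum_{j\ne i}\frac{a_{ij}}{d_{ij}}(g_i-g_j),\qquad a_{ij}=\int_{L_i\cap L_j}\rho\,d\mathcal H^{d-1},\qquad d_{ij}=|y_i-y_j|.
$$
Its kernel consists of the constant vectors [12].

For $0<t\le1/2$, call a function $f$ on $\Omega$ **$t$-admissible** if
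$$\int f\,d\rho=0,\qquad -1/t\le f\le1 .$$
Say that $f$ is **of divergence type** if $\rho f=-\operatorname{div}(\rho Z)$ for a Lipschitz field $Z$ with $|Z|\le1$ and $Z=0$ on $\partial\Omega$.

Given $v\in U$ and an admissible $f$, we always write $G\in\mathbb R^J$ for a solution of
$$
(HG)_i=\int_{L_i(v)}f\,d\rho,\qquad i=1,\dots,J. \tag{1}
$$
We identify vectors with functions on $\{y_i\}$, and write $\xi(G)=\int G\,d\xi$ for a signed measure $\xi$.

**Lemma 5.** Suppose the supports of $\nu$ and $\nu'$ have union $\{y_1,\dots,y_J\}$. Put $\xi=\nu'-\nu$. For $0<r<1$, let $m(v(r))=(1-r)\nu+r\nu'$, and let $G_r$ solve (1) at $v(r)$. Then
$$\Big|\int(\varphi_{\nu'}-\varphi_\nu)f\,d\rho\Big|\le\int_0^1|\xi(G_r)|\,dr .$$

*Proof.* By (S2) and the inverse function theorem, $v(r)$ can be chosen $C^1$, with $H\dot v=\xi$. Since $H$ is symmetric,
$$\frac d{dr}\int\Phi_{v(r)}f\,d\rho=\sum_i\dot v_i\int_{L_i}f\,d\rho=\dot v\cdot HG_r=\xi(G_r).$$
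Integrate, using (S1) at the endpoints. Additive constants do not matter because $f$ has mean zero. ∎

**Lemma 6.** Let $\nu,\nu'\in\mathcal P_\infty$, $u=\varphi_{\nu'}-\varphi_\nu$ and $0<t\le1/2$. There are $t$-admissible functions $f_0,f_1$ of divergence type such that
$$\|T_{\nu'}-T_\nu\|^2\le C\Big(t+\Big|\int uf_0\,d\rho\Big|+\Big|\int uf_1\,d\rho\Big|\Big).$$

*Proof.* Write $T_0=T_\nu$ and $T_1=T_{\nu'}$, and let $T_k^t$ be the mollification of $T_k$ at scale $t$. Then $|T_k^t|\le1$ and $0\le\operatorname{div}T_k^t\le C/t$. The Hessian of a convex $1$-Lipschitz function has mass at most $C$ on the unit neighbourhood of $\Omega$. Hence $\int|T_k^t-T_k|\,d\rho\le Ct$.

Let $p$ be the Minkowski gauge of $\Omega$ and put $\chi=\min\{1,(1-p)/t\}$ on $\Omega$. The set $\{\chi<1\}$ has measure at most $Ct$. Almost everywhere on it, $x\cdot\nabla p=p\ge1/2$ and $|\nabla p|\le1/r_0$. Therefore
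$$0\le\nabla\chi\cdot(T_k^t-2x/r_0)\le C/t .$$
The bounded fields $W_k=\chi\,(T_k^t-2x/r_0)$ thus satisfy $-C\le\rho^{-1}\operatorname{div}(\rho W_k)\le C/t$. For a large constant $C_1$, the functions $f_k=-(C_1\rho)^{-1}\operatorname{div}(\rho W_k)$ are $t$-admissible and of divergence type. Integrating by parts,
$$C_1\int u(f_1-f_0)\,d\rho=\int\chi\,(T_1^t-T_0^t)\cdot(T_1-T_0)\,d\rho=\|T_1-T_0\|^2+O(t).\qquad∎$$

## 3. The structure of $G$

In this section $v\in U$, $f$ is $t$-admissible, and $G$ solves (1). Write $m_i=m_i(v)$, $m(S)=\sum_{i\in S}m_i$, and
$$s(\sigma)=\min\{\sigma,\sigma^2/t\}.$$

The set $\{(x,w):x\in L_i(w)\}$ is convex. By Prékopa's theorem, $w\mapsto m_i(w)$ is log-concave on $\mathbb R^J$. The tangent inequality at $v$ gives
$$
m_i(v+g)\le m_i\exp\big((Hg)_i/m_i\big)\qquad\text{for all }g\in\mathbb R^J. \tag{2}
$$
So no cell can grow much along the direction $G$. Since the total mass is one, little mass can be lost.

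**Lemma 7.** For $0<\sigma\le1$,
$$\sum_i\Big(\sqrt{m_i}-\sqrt{m_i(v+\sigma G)}\Big)^2\le4s(\sigma).$$

*Proof.* Let $\bar f_i$ be the $\rho$-average of $f$ on $L_i(v)$. Put $q_i=m_i(v+\sigma G)$ and $Q_i=m_ie^{\sigma\bar f_i}$. By (2), $q_i\le Q_i\le e^\sigma m_i$. The sum in the statement is therefore at most
$$\sum|q_i-m_i|=2\sum(q_i-m_i)_+\le2(e^\sigma-1)\le4\sigma .$$

Now let $\sigma\le t$, so that $|\sigma\bar f_i|\le1$. From $(1-\bar f_i)(\bar f_i+1/t)\ge0$ and $\sum m_i\bar f_i=0$ we get $\sum m_i\bar f_i^2\le1/t$. For $|z|\le1$ we have $e^z\le1+z+z^2$ and $|e^{z/2}-1|\le|z|$. Hence
$$\sum(\sqrt{Q_i}-\sqrt{q_i})^2\le\sum(Q_i-q_i)\le\frac{\sigma^2}t,\qquad\sum(\sqrt{Q_i}-\sqrt{m_i})^2\le\frac{\sigma^2}t .$$
The triangle inequality completes the proof. ∎

### Differences of convex functions

Let $\mathcal C$ be the class of convex functions $\psi:\mathbb R^d\to\mathbb R$ for which $\psi(y)-\max_{x\in\Omega}x\cdot y$ has oscillation at most $\operatorname{diam}\Omega$ on $\mathbb R^d$. This class is closed under averaging and adding constants. Every subgradient of $\psi\in\mathcal C$ lies in $\Omega$. By coercivity, every interior point of $\Omega$ is a subgradient of $\psi$ at some point.

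Call $h$ an **$s$-gap** if $h=\psi^+-\psi^-$ with $\psi^\pm\in\mathcal C$, $\min_{\mathbb B}h=0$, and there is a set $E\subset\Omega$ with $\rho(E)\le s$ such that
$$
\text{every }x\in\Omega\setminus E\text{ lies in }\partial\psi^-(z)\text{ for some }z\text{ with }h(z)=0. \tag{3}
$$
Such an $h$ is $C$-Lipschitz, so $0\le h\le C$ on $\mathbb B$.

Define
$$\psi_\sigma(y)=\max_{x\in\Omega}\big(x\cdot y-\Phi_{v+\sigma G}(x)\big),\qquad G^\sigma=\frac{\psi_0-\psi_\sigma}\sigma,\qquad D_\sigma=\{i:m_i(v+\sigma G)=0\}.$$

**Proposition 8.** For $0<\sigma\le1$:

1. $m(D_\sigma)\le4s(\sigma)$, and $G^\sigma(y_i)=G_i$ for $i\notin D_\sigma$. Moreover $\min G\le G^\sigma\le\max G$ on $\mathbb R^d$.
2. $G^\sigma-G^{\sigma/2}=\frac2\sigma h^\sigma$, where $h^\sigma$ is a $2s(\sigma)$-gap that vanishes at $y_i$ for all $i\notin D_\sigma$.
3. $G^1-\min_{\mathbb B}G^1$ is a $1$-gap.

*Proof.* Each $\Phi_w$ is $1$-Lipschitz, so $\psi_\sigma\in\mathcal C$. This gives item 3, with $E=\Omega$.

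Lemma 7 bounds $m(D_\sigma)$. If $L_i(v+\sigma G)$ is nonempty, then $\psi_\sigma(y_i)=-v_i-\sigma G_i$. Also $\sigma\min G\le\Phi_{v+\sigma G}-\Phi_v\le\sigma\max G$. This proves item 1.

For item 2, we have $h^\sigma=\psi^+-\psi^-$ with $\psi^+=\psi_{\sigma/2}$ and $\psi^-=(\psi_0+\psi_\sigma)/2$. The function $x\cdot y-\Phi_{v+\sigma G}(x)$ is jointly concave in $(x,\sigma)$. So $\psi_\sigma(y)$ is concave in $\sigma$, and $h^\sigma\ge0$.

For $i\notin D_\sigma$, consider the nonempty Minkowski average
$$L_i'=\tfrac12L_i(v)+\tfrac12L_i(v+\sigma G)\subset L_i(v+\sigma G/2).$$
All three cells are nonempty, so $h^\sigma(y_i)=0$. Since $L_i(v)\subset\partial\psi_0(y_i)$ and $L_i(v+\sigma G)\subset\partial\psi_\sigma(y_i)$, we have $L_i'\subset\partial\psi^-(y_i)$.

The sets $L_i'$ are disjoint up to null sets. By log-concavity of $\rho$ and Lemma 7,
$$\rho\Big(\bigcup_{i\notin D_\sigma}L_i'\Big)\ge\sum_i\sqrt{m_i\,m_i(v+\sigma G)}\ge1-2s(\sigma).$$
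Take $E$ to be the complement of this union. ∎

### The oscillation of $G$

**Lemma 9.** We have $\operatorname{osc}G\le C/t$. If $f$ is of divergence type, then $\operatorname{osc}G\le C\log(1/t)$.

*Proof.* Of the pointwise bounds on $f$ we use only $|f|\le1/t$, so the argument also applies to $-G$. Normalize $G$ to have $m$-median zero. It suffices to bound $\max G$. For $\lambda\ge0$ put $S_\lambda=\{i:G_i>\lambda\}$ and $g=(G-\lambda)_+$. Note that $m(S_\lambda)\le1/2$.

*Step 1: a maximum principle.* We claim that
$$
\max G\le\lambda+Ct^{-1}m(S_\lambda)^{1/d}. \tag{4}
$$
For $i\in S_\lambda$ we have $(Hg)_i\le(HG)_i\le m_i/t$. By (2), the cells of $v'=v+tg/2$ indexed by $S_\lambda$ have total mass at most $e^{1/2}m(S_\lambda)<1$.

Suppose $A=\max g>0$. Choose $i_0$ with $g_{i_0}=A$, and $x_0\in L_{i_0}(v)$. If $|x-x_0|<tA/4$, then
$$\Phi_{v'}(x)\ge\Phi_v(x)-2|x-x_0|+tA/2>\Phi_v(x).$$
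So the cells just considered cover $\Omega\cap B(x_0,tA/4)$. Their mass is less than one, which forces $tA/4\le\operatorname{diam}\Omega$. By convexity of $\Omega$, the ball then has mass at least $c(tA)^d$. This proves (4). Taking $\lambda=0$ gives the first assertion.

*Step 2: a perimeter bound.* For a set $S$ of indices put
$$P(S)=\sum_{i\in S,\,j\notin S}a_{ij},\qquad V(S)=\sum_{i<j,\ \{i,j\}\cap S\ne\emptyset}a_{ij}d_{ij}.$$
Apply the divergence theorem to $\rho(x)(x/r_0-y_i)$ on $L_i(v)$, and sum over $i\in S$. The flux through $\partial\Omega$ is nonnegative. The unit normal from $L_i$ to $L_j$ is $(y_j-y_i)/d_{ij}$, so a face with $i,j\in S$ contributes exactly $a_{ij}d_{ij}$. The remaining faces contribute $O(P(S))$, and the volume integral is $O(m(S))$. Thus $V(S)\le C(m(S)+P(S))$.

Taking all indices shows that $V\le C$. The relative isoperimetric inequality in $\Omega$ gives $m(S_\lambda)\le CP(S_\lambda)$. Therefore
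$$V(S_\lambda)\le C\min\{1,P(S_\lambda)\}.$$

*Step 3: exponential tails.* Let $f$ be of divergence type, and put
$$I(\lambda)=\sum_{i<j}a_{ij}|g_i-g_j|=\int_\lambda^\infty P(S_{\lambda'})\,d\lambda'.$$
By (1), $(HG)_i$ is the flux of $-\rho Z$ out of $L_i$. Since $|Z|\le1$,
$$\sum_{i<j}\frac{a_{ij}}{d_{ij}}(g_i-g_j)^2\le\sum_{i<j}\frac{a_{ij}}{d_{ij}}(g_i-g_j)(G_i-G_j)=g\cdot HG\le I(\lambda).$$
Cauchy–Schwarz gives $I(\lambda)^2\le I(\lambda)V(S_\lambda)$. By Step 2, $I(0)\le C$ and $I\le-CI'$ almost everywhere. Hence
$$m(S_{\lambda+1})\le C\int_\lambda^{\lambda+1}P(S_{\lambda'})\,d\lambda'\le CI(\lambda)\le Ce^{-c\lambda}.$$
Now apply (4) with $\lambda=C\log(1/t)$, chosen so that $m(S_\lambda)\le t^d$. ∎

**Proof of Proposition 3.** For finitely supported measures, combine Lemmas 5, 6 and 9 with $|\xi(G)|\le\|\xi\|_1\operatorname{osc}G$. In general, push both measures forward by measurable maps $\pi_k:\mathbb B\to\mathbb B$ with finite range and $|\pi_k(y)-y|\le1/k$. This does not increase total variation. Let $k\to\infty$ and use (S1). ∎

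## 4. Approximation of gaps

Let $\mathcal F_N$ be the class of functions
$$F(y)=\big(b_{k(y)}(y)\big)_+,$$
where $b_1,\dots,b_N,\ell_1,\dots,\ell_N$ are affine and $k(y)$ is the first index maximizing $\ell_k(y)$. Put $\mathcal F_0=\{0\}$. These classes increase with $N$.

**Lemma 10.** Let $h$ be an $s$-gap, $\tau>0$ and $K=s^{1/2}\tau^{-d/2}$. There is $h_\tau\in\mathcal F_N$, with $N\le CK\log(2+K)$, such that
$$(h-7\tau)_+\le h_\tau\le h\quad\text{on }\mathbb B .$$
If $7\tau\ge\max_{\mathbb B}h$, we take $h_\tau=0$.

The factor $s^{1/2}$ is what produces the exponent $2/(d+1)$.

*Proof.* Assume $7\tau<\max_{\mathbb B}h$, so that $\tau\le C$. Put $\psi=(\psi^++\psi^-)/2$ and $Y=\{y\in\mathbb B:h(y)>2\tau\}$. For $y\in Y$ define
$$
\begin{aligned}
X(y)&=\{x:\psi(z)\ge\psi(y)+x\cdot(z-y)-\tau\ \text{ for all }z\},\\
M(y)&=\{z:\psi(y+z)+\psi(y-z)-2\psi(y)\le\tau\}.
\end{aligned}
$$
Since $\psi\in\mathcal C$, the set $X(y)$ is a compact convex subset of $\Omega$. The second difference defining $M(y)$ is at least $2r_0|z|-C$. So $M(y)$ is a symmetric convex body contained in $B(0,C)$.

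*Step 1: $X(y)\subset E$.* Suppose $x\in X(y)\setminus E$, and take $z$ as in (3). Then $\psi^-(z)=\psi(z)$, so
$$\psi^-(y)\ge\psi(z)+x\cdot(y-z)\ge\psi(y)-\tau .$$
This says $h(y)\le2\tau$, a contradiction.

*Step 2: the Lebesgue volumes satisfy $|X(y)|\,|M(y)|\ge c\tau^d$.* Subtracting an affine function from $\psi$ translates $X(y)$ and leaves $M(y)$ unchanged. So for this step we may assume $\psi\ge0=\psi(y)$. The support function of $X(y)$ is [20, Section 23]
$$z\mapsto\inf_{\lambda>0}\frac{\psi(y+\lambda z)+\tau}\lambda .$$
Let $z\in\partial M(y)$, so that $\psi(y+z)+\psi(y-z)=\tau$. The infimum is at least $\psi(y+z)$. This follows from convexity when $\lambda\ge1$, and from $\tau\ge\psi(y+z)$ when $\lambda\le1$.

Adding the bounds for $z$ and $-z$ shows that $X(y)-X(y)\supset\tau M(y)^\circ$, where $M(y)^\circ$ is the polar body. John's theorem gives $|M|\,|M^\circ|\ge c$, and the Rogers–Shephard inequality gives $|X-X|\le4^d|X|$. This proves Step 2.

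Since $|X(y)|\le|E|\le Cs$ and $|M(y)|\le C$, it follows that $K\ge c$. As $K^2=s\tau^{-d}$, every $y\in Y$ satisfies
$$
|X(y)|\ge s/K\qquad\text{or}\qquad|M(y)|\ge c/K. \tag{5}
$$

*Step 3: tangent planes.* A convex body contains an open ellipsoid with at least $d^{-d}$ of its volume, and ellipsoids have finite VC dimension. The $\epsilon$-net theorem [10] therefore gives the following. If $|A|\le a$ and $0<\epsilon\le1$, some set of at most $C\epsilon^{-1}\log(2/\epsilon)$ points meets the interior of every convex subset of $A$ of volume at least $\epsilon a$.

Apply this once to $E$ and once to a ball of radius $C$. We obtain two nets, with at most $CK\log(2+K)$ points in total. By (5), for every $y\in Y$, either the first net meets $\operatorname{int}X(y)$ or the second meets $y+M(y)/2$.

For each point of the first net in $\operatorname{int}\Omega$, take the supporting affine function of $\psi$ with that slope. For each point of the second net, take a supporting affine function of $\psi$ at that point. Call these functions $\ell_1,\dots,\ell_N$. Then
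$$
\max_k\ell_k(y)\ge\psi(y)-\tau\qquad\text{for all }y\in Y. \tag{6}
$$
If the slope of some $\ell_k$ lies in $X(y)$, this follows from the definition of $X(y)$. Otherwise some $\ell_k$ supports $\psi$ at a point $y+z$ with $2z\in M(y)$. With the normalization of Step 2,
$$\ell_k(y)=2\ell_k(y+z)-\ell_k(y+2z)\ge2\psi(y+z)-\psi(y+2z)\ge-\tau ,$$
which is (6).

*Step 4: construction of $h_\tau$.* By the sum rule for subdifferentials, $\ell_k=(\ell_k^++\ell_k^-)/2$ with affine functions $\ell_k^\pm\le\psi^\pm$. Put $\beta_k=\ell_k^+-\ell_k^-$. For $y\in Y$, the two nonnegative numbers $\psi^\pm(y)-\ell^\pm_{k(y)}(y)$ have sum at most $2\tau$, by (6). Hence
$$
|h(y)-\beta_{k(y)}(y)|\le2\tau\qquad\text{for all }y\in Y. \tag{7}
$$
The set $A_k=\{y\in\mathbb B:k(y)=k,\ \beta_k(y)>5\tau\}$ is convex. By (7), $h$ takes no value in $(2\tau,3\tau]$ on it. By connectedness, $A_k$ is either contained in $Y$ or disjoint from $Y$. Put $b_k=\beta_k-5\tau$ if $A_k\subset Y$, and $b_k=0$ otherwise. Let $h_\tau(y)=(b_{k(y)}(y))_+$.

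If $y\in\mathbb B$ and $h_\tau(y)>0$, then $y\in Y$, and (7) gives $h_\tau(y)\le h(y)$. If $h(y)>7\tau$, then $y\in A_{k(y)}\cap Y$. In that case $A_{k(y)}\subset Y$, and (7) gives $h_\tau(y)\ge h(y)-7\tau$. ∎

## 5. The upper bounds

It suffices to treat finitely supported $\nu$. Indeed, in general we apply the maps $\pi_k$ from the proof of Proposition 3 to the sample, and pass to the limit by (S1) and dominated convergence. So let $\nu$ have exactly $J<\infty$ atoms, and put $\xi=\nu_n-\nu$.

**Lemma 11.** With probability at least $1-1/n$, the following holds simultaneously for all $N\ge1$, all $F,F'\in\mathcal F_N$ and all $\lambda\in\mathbb R$. The set $A=\{F-F'>\lambda\}$ satisfies
$$
\Big(\sqrt{\nu_n(A)}-\sqrt{\nu(A)}\Big)^2\le\Delta_N:=\frac{C\min\{N,J\}\log n}n . \tag{8}
$$

*Proof.* We use the relative deviation inequalities of Vapnik and Chervonenkis [4, Theorem 5.1]. Suppose a class of sets cuts out at most $\mathcal S$ subsets of any $2n$ points. Then with probability at least $1-2\alpha$, the left side of (8) is at most $4n^{-1}\log(4\mathcal S/\alpha)$ for all sets in the class.

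For fixed $N$, the triple $(F,F',\lambda)$ has $D\le CN$ real parameters. Whether a given point lies in $A$ is determined by the signs of $CN^2$ linear forms in these parameters. A family of $Q$ linear forms on $\mathbb R^D$ has at most $(CQ)^D$ sign patterns. Hence $\log\mathcal S\le CN\log n$ for $N\le n$. On the support of $\nu$ we also have $\mathcal S\le2^J$.

Take $\alpha=n^{-4}$ and a union bound over the classes with $N\le n$ and the class of all subsets of the support. For $N>n$, (8) follows from this last class if $J\le n$, and it is trivial if $J>n$. ∎

From now on we work on this event. The rest of the argument is deterministic, so $f$ and $G$ may depend on the sample. Put $\delta=(\log n)^2/n$.

**Proposition 12.** Let $1/n\le t\le1/2$, let $f$ be $t$-admissible, and let $0<q\le\gamma\le1/2$. Put $\Lambda=C\log n$ if $f$ is of divergence type, and $\Lambda=Cn$ otherwise. Then
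$$
\Big|\int(\varphi_{\nu_n}-\varphi_\nu)f\,d\rho\Big|\le\frac C\gamma\Big[\frac1n+\delta^\gamma J^{\gamma-q}\sum_\sigma\frac{s(\sigma)^{1-\gamma+q/2}}\sigma\sum_\tau\tau^{1-dq/2}\Big]. \tag{9}
$$
The sums run over powers of two with $n^{-4}\le\sigma\le1$ and $n^{-5}\le\tau\le\min\{C,\Lambda\sigma\}$.

*Proof.* Fix $r\in(0,1)$. Put $m=(1-r)\nu+r\nu_n$, $\theta=\min\{r,1-r\}$, and $G=G_r$ as in Lemma 5. Then $\nu+\nu_n\le m/\theta$, and $\operatorname{osc}G\le\Lambda$ by Lemma 9.

Let $\sigma_*$ be the smallest value of $\sigma$ in (9). By Proposition 8, on the atoms,
$$
G=G^1-\sum_\sigma\frac2\sigma h^\sigma+\big(G-G^{\sigma_*/2}\big). \tag{10}
$$
The last term is bounded by $\Lambda$ and supported on a set of $m$-mass at most $Cn^{-4}$. Its integral against $|\xi|$ is at most
$$\Lambda\min\{2,Cn^{-4}/\theta\}\le C\Lambda n^{-2}\theta^{-1/2}\le C\theta^{\gamma-1}/n.$$

Next fix $\sigma$, and write $h=h^\sigma$ and $s=s(\sigma)$. On $\mathbb B$ we have $h\le\min\{C,\Lambda\sigma\}$. Lemma 10 gives
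$$h=\sum_\tau(h_\tau-h_{2\tau})+O(n^{-5})\quad\text{on }\mathbb B.$$
After multiplication by $2/\sigma$ and summation over $\sigma$, the remainders contribute $O(1/n)$ to $\xi(G)$.

The increment $W=h_\tau-h_{2\tau}$ satisfies $|W|\le14\tau$ on $\mathbb B$ and vanishes at the atoms outside $D_\sigma$. It is a difference of two elements of $\mathcal F_N$, with $N\le Cs^{1/2}\tau^{-d/2}\log n$. If $N=0$, then $W=0$. Otherwise, since $\min\{N,J\}^\gamma\le N^qJ^{\gamma-q}$,
$$\Delta_N^\gamma\le C\delta^\gamma J^{\gamma-q}s^{q/2}\tau^{-dq/2}.$$

Let $\lambda>0$ and $A=\{\pm W>\lambda\}$. Then $(\nu+\nu_n)(A)\le m(D_\sigma)/\theta\le4s/\theta$. Combining this with (8),
$$|\xi(A)|\le C\min\big\{s/\theta,\ (\Delta_Ns/\theta)^{1/2}\big\}\le C(s/\theta)^{1-\gamma}\Delta_N^\gamma .$$
Integration over $0<\lambda<14\tau$ yields
$$|\xi(W)|\le C\theta^{\gamma-1}\delta^\gamma J^{\gamma-q}s^{1-\gamma+q/2}\tau^{1-dq/2}.$$

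Since $\xi$ has total mass zero, $G^1$ in (10) may be replaced by the $1$-gap $G^1-\min_{\mathbb B}G^1$, which is at most $\min\{C,\Lambda\}$ on $\mathbb B$. It obeys the same estimate as the term $\sigma=1$.

We have bounded $|\xi(G_r)|$ by $C\theta^{\gamma-1}$ times the bracket in (9). Lemma 5 and $\int_0^1\theta^{\gamma-1}dr\le2/\gamma$ complete the proof. ∎

**Upper bound in Theorem 1.** Apply Lemma 6 with $t=1/n$, and then (9). Suppose that
$$dq<2,\qquad\gamma+\frac{(d-1)q}2\le1 .$$
By the first condition, the sum over $\tau$ is geometric and at most $C\Lambda\sigma^{1-dq/2}$. Since $s(\sigma)\le\sigma$, the double sum is at most
$$C\Lambda\sum_\sigma\sigma^{1-\gamma-(d-1)q/2}\le C(\log n)^2 .$$
Therefore $\|T_{\nu_n}-T_\nu\|^2\le C(\log n)^3J^{\gamma-q}n^{-\gamma}$. Each of the following choices satisfies both conditions.

| Dimension | $\gamma$ | $q$ | $J^{\gamma-q}n^{-\gamma}$ |
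|---|---|---|---|
| $d\le3$ | $1/2$ | $1/2$ | $n^{-1/2}$ |
| $d\ge4$ | $2/(d+1)$ | $2/(d+1)$ | $n^{-2/(d+1)}$ |
| $d\ge4$ | $1/2$ | $1/(d-1)$ | $J^{\frac{d-3}{2(d-1)}}n^{-1/2}$ |

The complement of the event in Lemma 11 contributes at most $4/n$ to the risk. ∎

**Upper bound in Theorem 2.** Let $u=\varphi_{\nu_n}-\varphi_\nu$. It has mean zero and satisfies $|u|\le C$ on $\Omega$. For a set $A$ with $\rho(A)=t\in[1/n,1/2]$, the function $f=1-\mathbf 1_A/t$ is $t$-admissible.

Apply (9) with $\gamma=q=\kappa$. The sum over $\tau$ is at most $C\log n$, and
$$\sum_\sigma\frac{s(\sigma)^{1-\kappa/2}}\sigma=\sum_{\sigma\ge t}\sigma^{-\kappa/2}+t^{\kappa/2-1}\sum_{\sigma<t}\sigma^{1-\kappa}\le Ct^{-\kappa/2}\le Ct^{-1/4}.$$
Hence $|t^{-1}\int_Au\,d\rho|\le B_nt^{-1/4}$, where $B_n=C(\log n)^2n^{-\kappa}$.

This holds for every such $A$, so $\rho(|u|>B_nt^{-1/4})\le2t$ for all $t\in[1/n,1/2]$. Integrating the square of the decreasing rearrangement of $|u|$ gives $\|u\|^2\le CB_n^2+C/n$. The exceptional event contributes another $C/n$. ∎

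## 6. The lower bounds

We use Assouad's lemma [22, Chapter 2] in the following form. Consider targets indexed by $\omega\in\{0,1\}^K$. Suppose that the laws of the $n$-sample are within total variation distance $1/2$ whenever two indices differ in one coordinate. Suppose also that there are disjoint sets $A_1,\dots,A_K$ such that the function to be estimated, restricted to $A_k$, depends only on $\omega_k$. If its two versions on each $A_k$ have squared $L^2(\rho)$ distance at least $\Delta$, then the minimax risk is at least $cK\Delta$.

### Two atoms

Fix a unit vector $e$, and consider the two targets $(\frac12\pm\eta)\delta_e+(\frac12\mp\eta)\delta_{-e}$ with $\eta=c/\sqrt n$. By Pinsker's inequality their sample laws are within distance $1/2$.

The two maps differ by $2$ on a slab of mass $2\eta$, whose width is at least $c\eta$. The difference of the potentials is constant on each side of the slab, and these two constants differ by at least $c\eta$. Each side has mass at least $1/4$.

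This gives the lower bounds $cn^{-1/2}$ for maps and $c/n$ for potentials. It settles Theorem 1 for $d\le3$ and Theorem 2 for $d\le4$.

### Maps in dimension $d\ge4$

We place many small lens-shaped cells along a spherical discontinuity. Let $R=r_0/3$ and $0<\eta\le\eta_0$, where $\eta_0$ is a small constant. Let $\mathcal N$ be a maximal $\eta$-separated subset of the unit sphere, and define
$$\varphi^0(x)=\max\Big\{0,\ \max_{e\in\mathcal N}x\cdot e-R\Big\}.$$
Then $|\mathcal N|\le C\eta^{1-d}$. On $\Omega$ we have $(|x|-R)_+-C\eta^2\le\varphi^0\le(|x|-R)_+$.

For a unit vector $e$ and a number $a\le\eta^2$, put
$$\ell_{e,a}(x)=\tfrac12(x\cdot e-R)+a,\qquad D(e,a)=\{x\in\Omega:\ell_{e,a}(x)>\varphi^0(x)\}.$$
On $D(e,a)$ we have $x\cdot e>R-2\eta^2$ and $|x|<R+C\eta^2$. It follows that $D(e,a)\subset B(Re,C_2\eta)$ for a constant $C_2$.

In the other direction, $D(e,\eta^2)$ contains the cylinder
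$$\{|x\cdot e-R|\le\eta^2/2,\ \ |x-(x\cdot e)e|\le c\eta\},$$
because there $\ell_{e,\eta^2}\ge3\eta^2/4>\varphi^0$. So $\rho(D(e,\eta^2))\ge2p$, where $p=c_2\eta^{d+1}$ and $c_2$ is a small constant.

Choose unit vectors $e_1,\dots,e_K$, with $c\eta^{1-d}\le K\le C\eta^{1-d}$, such that the balls $B(Re_k,C_2\eta)$ are disjoint. These balls lie in $\{R/2<|x|<2R\}$. Put $\Delta=\frac14\min\{p,\sqrt{p/n}\}$.

The function $a\mapsto\rho(D(e_k,a))$ is continuous and vanishes for very negative $a$. So there are $a_k^0<a_k^1\le\eta^2$ at which it equals $p$ and $p+\Delta$. Define
$$\varphi_\omega=\max\Big\{\varphi^0,\ \max_k\ell_{e_k,a_k^{\omega_k}}\Big\},\qquad\nu_\omega=(\nabla\varphi_\omega)_\#\rho .$$
Since $\varphi_\omega$ is convex, $T_{\nu_\omega}=\nabla\varphi_\omega$.

All these targets have the same atoms, at most $C\eta^{1-d}$ in number, and every atom has mass at least $p$. For the atoms $e_k/2$ this holds by construction. The cell of $0$ contains $B(0,R/2)$. The cell of $e\in\mathcal N$ contains $\{2R<|x|<3R,\ |x/|x|-e|<\eta/2\}$, which has mass at least $c\eta^{d-1}$.

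Changing $\omega_k$ changes the map only on $A_k=D(e_k,a_k^1)\setminus D(e_k,a_k^0)$, a set of mass $\Delta$. There the map switches between $e_k/2$ and an element of $\{0\}\cup\mathcal N$, so it moves by at least $1/2$. The $\chi^2$ divergence between the two targets is at most $(2\Delta)^2/p\le1/(4n)$. By Pinsker's inequality, Assouad's lemma applies. If $\eta\ge n^{-1/(d+1)}$, it gives the lower bound
$$cK\Delta\ge c\,\eta^{(3-d)/2}n^{-1/2}.$$

Take $\eta=C\max\{J^{-1/(d-1)},n^{-1/(d+1)}\}$, with $C$ large enough that the targets have at most $J$ atoms. The bound becomes $c\mathcal R(n,J)$. If this value of $\eta$ exceeds $\eta_0$, then $\min\{J,n\}\le C$, so $\mathcal R(n,J)\le Cn^{-1/2}$ and the two-atom bound suffices. This completes the proof of Theorem 1. ∎

### Potentials in dimension $d\ge5$

Take $K\ge c\eta^{-d}$ disjoint balls $A_k\subset\Omega$ of radius $\eta=cn^{-1/d}$, each of mass at most $1/(2n)$. Choose smooth functions $b_k$ supported in $A_k$ with
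$$\int b_k\,d\rho=0,\qquad |D^2b_k|\le1,\qquad\|b_k\|^2\ge c\eta^{d+4}.$$
A weighted difference of two disjointly supported rescaled bumps has these properties.

For small $c$, the functions $c(|x|^2/2+\sum_k\omega_kb_k)$ are convex, have gradients in $\mathbb B$ on $\Omega$, and all have the same mean. Neighbouring targets are within total variation distance $1/(2n)$, so their sample laws are within $1/2$. Assouad's lemma gives the bound $cK\eta^{d+4}\ge cn^{-4/d}$. This completes the proof of Theorem 2. ∎

## 7. Proof of Corollary 4

**(a)** Let $y_1,\dots,y_k$, with $k\le n$, be the atoms of $\nu_n$. Up to a translation of $v$ and an additive constant, the objective of [3] for the cost $|x-y|^2/2$ is
$$F_\varepsilon(v)=\int\varepsilon\log\sum_ie^{(x\cdot y_i+v_i)/\varepsilon}\,d\rho-\nu_n(v),\qquad F_0(v)=\int\Phi_v\,d\rho-\nu_n(v).$$
We have $F_0\le F_\varepsilon\le F_0+\varepsilon\log n$. We need an error bound of the type found in [5, 15]:
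$$
\|\nabla\Phi_v-T_{\nu_n}\|^2\le C\big(F_0(v)-\min F_0\big)^{1/2}. \tag{11}
$$

To prove it, write $T_{\nu_n}(x)=y_{i(x)}$ and $D(x)=\Phi_v(x)-x\cdot y_{i(x)}-v_{i(x)}\ge0$. By duality, $\int D\,d\rho=F_0(v)-\min F_0$. For a unit vector $e$ and $0<\lambda\le1$,
$$\lambda e\cdot T_{\nu_n}(x)\le\Phi_v(x+\lambda e)-\Phi_v(x)+D(x),\qquad\lambda e\cdot\nabla\Phi_v(x)\ge\Phi_v(x)-\Phi_v(x-\lambda e).$$
The second difference of $\Phi_v$ with step $\lambda e$ is nonnegative and has integral at most $C\lambda^2$. Letting $e$ range over the signed coordinate vectors gives
$$\int|\nabla\Phi_v-T_{\nu_n}|\,d\rho\le C\Big(\lambda+\lambda^{-1}\int D\,d\rho\Big).$$
Both maps are bounded by one, so optimizing in $\lambda$ proves (11).

The function $F_0$ has a minimizer in the cube $[-\operatorname{diam}\Omega,\operatorname{diam}\Omega]^k$, because the dual potential is $(\operatorname{diam}\Omega)$-Lipschitz. Stochastic subgradients of $F_\varepsilon$ have norm at most $2$. By the standard bound [16], $n^3$ projected steps on this cube, with step size $1/n$, give an average $\bar v$ whose expected suboptimality over the cube is at most $C/n$.

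Hence $\mathbb EF_0(\bar v)-\min F_0\le C(\log n)/n$. By (11), $\mathbb E\|\nabla\Phi_{\bar v}-T_{\nu_n}\|^2\le C\sqrt{(\log n)/n}$. Theorem 1 completes the proof.

**(b)** Let $\Omega_n$ be the convex hull of the source sample. By [2], $\mathbb E\rho(\Omega\setminus\Omega_n)\le Cn^{-2/(d+1)}$. Choose $v$ so that $\widehat T=\nabla\Phi_v$ transports the uniform measure on $\Omega_n$ to $\nu_n$.

Then $\widehat T=T_{\nu'}$ for $\nu'=\widehat T_\#\rho$, and $\|\nu'-\nu_n\|_1\le2\rho(\Omega\setminus\Omega_n)$. Apply Proposition 3 with $t=1/n$, and then Theorem 1. ∎
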